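\documentclass{llncs}

\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\lar}{\leftarrow}
\newcommand{\At}{\mathit{At}}
\newcommand{\lm}{\mathit{lm}}
\newcommand{\bd}{\mathit{bd}}
\newcommand{\hs}{\mathit{hset}}
\newcommand{\cl}{\mathit{cl}}
\newcommand{\pad}{\mathit{pad}}
\newcommand{\Def}{\mathit{Def}}
\newcommand{\app}{\mathit{app}}
\newcommand{\err}{\mathit{err}}
\newcommand{\inn}{\mathit{in}}
\newcommand{\out}{\mathit{out}}
\newcommand{\n}{\mathbf{not}}

\begin{document}

\title{Succinctness of logic programs with monotone cardinality atoms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We study the succinctness of {\em mca-programs}, whose clauses are made of
expressions $kX$ stating that at least $k$ atoms of $X$ hold. Marek,
Niemel\"a and Truszczy\'nski proved that mca-programs generalize (1) normal
programs, (2) the cardinality programs of Niemel\"a, Simons and Soininen,
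and (3) disjunctive programs under the possible-model semantics. We prove
that generalizations (1) and (3) are strict, even if auxiliary atoms may be
used freely. Every clause-by-clause translation into either formalism that
preserves stable models one-to-one needs size $\Omega(n\log\log k)$ for the
clause $h\lar kX$, where $|X|=n\geq 2k$. If the correspondence may be
many-to-one, linear size suffices. The proof also shows that monotone
circuits for the majority function need $\Omega(n\log\log n)$ gates. To our
knowledge, only linear lower bounds were known for both problems.
\end{abstract}

\section{Introduction}\label{intro}

We study the cost of removing {\em monotone cardinality atoms} ({\em
mc-atoms}) from logic programs. An mc-atom $kX$ holds when at least $k$
members of a finite set $X$ of atoms hold. Programs built of mc-atoms, or
{\em mca-programs}, were introduced by Marek, Niemel\"a and Truszczy\'nski
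\cite{mnt04}. Their main result embeds three formalisms in mca-programs:
normal programs \cite{gl88}, programs with cardinality atoms of \cite{nss99}
({\em NSS-programs}), and disjunctive programs with the possible-model
semantics \cite{si94}. They later extended it to monotone abstract
constraints \cite{mnt08}.

The three embeddings work clause by clause. They are {\em linear}, that is,
they increase size by at most a constant factor. They are also {\em
faithful}, that is, they preserve the intended models one-to-one, as is
needed when models are counted or enumerated. For NSS-programs, \cite{mnt04}
gives a converse embedding with the same properties. In this paper, we
decide whether the other two embeddings have such converses.

Earlier work shows that, with auxiliary atoms, they come close to having
them. Ferraris and Lifschitz \cite{fl05} eliminate cardinality constraints
at polynomial cost. Bomanson and Janhunen \cite{bj13} use sorting and
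selection networks to reduce the overhead to a polylogarithmic factor, and
the correctness of such {\em normalizations} in every context is studied in
\cite{bjn20}. With the network of Ajtai, Koml\'os and Szemer\'edi
\cite{aks83}, the clause $h\lar kX$ with $|X|=n$ becomes a normal program of
size $O(n\log k)$. In particular, the polynomial, faithful and modular
translations of Janhunen \cite{j06} do not tell the four formalisms apart.
We know of no earlier result that rules out a linear faithful normalization.

We rule it out. For $k\leq n/2$, every faithful translation into normal or
disjunctive programs needs size $\Omega(n\log\log k)$ for the clause
$h\lar kX$ (Theorem \ref{main}). We also construct a linear translation into
normal programs that preserves stable models up to multiplicity. These
results determine all linear translatability relations among the four
formalisms (Theorem \ref{class}). With faithfulness there are exactly two
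levels, and without it there is one.

The lower bound has two parts. First, every faithful translation of
$h\lar kX$ yields a Horn program that derives $h$ from exactly those subsets
of $X$ that have at least $k$ elements. Thus, negation is of no help.
Bessiere, Katsirelos, Narodytska and Walsh \cite{bknw09} found a similar
link between unit propagation and monotone circuits. Second, we prove that
such Horn programs are large. Here we cannot appeal to known results on
circuits. The lower bounds we are aware of for monotone circuits computing
one threshold function are linear, an example being Dunne's bound of about
$3.5n$ for majority (see \cite[Chapter 6]{w87}). Superlinear bounds are
known for problems with many outputs, such as sorting and merging
\cite{pv76}, and for selection in the restricted model of comparator
networks \cite{a69}.

We take one idea from each of these two lines of work. As in the bounds for
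sorting and merging, we switch inputs on one at a time, so that every gate
changes at most once. As in Alekseev's bound \cite{a69}, we track how many
true inputs it takes to switch a gate on. The new step is a sampling
argument that conceals many inputs at the same time. It lets us treat a
single output in an arbitrary, possibly cyclic, Horn program. As a result,
we also obtain superlinear bounds for monotone circuits and for
propagation-complete encodings of cardinality constraints.

\section{Mca-programs and their translations}\label{prelim}

We recall the terminology of \cite{mnt04}. An {\em mc-atom} is an expression
$kX$, where $X$ is a finite set of atoms and the {\em bound} $k$ is an
integer with $0\leq k\leq|X|$. A set of atoms $M$ satisfies $kX$, written
$M\models kX$, if $|M\cap X|\geq k$. We write $a$ for $1\{a\}$. An {\em
mca-clause} $r$ has the form
\begin{equation}\label{clause}
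A_0\lar A_1,\ldots,A_p,\n(A_{p+1}),\ldots,\n(A_q),
\end{equation}
where each $A_i=k_iX_i$ is an mc-atom. We denote its body by $\bd(r)$ and
set $\hs(r)=X_0$. The head may be absent. In that case $r$ is a {\em
constraint} and $\hs(r)=\emptyset$. Bodies and clauses are satisfied as in
propositional logic.

All programs in this paper are finite. The {\em size} of $kX$ is $|X|+1$.
The size $\|r\|$ of a clause is one plus the total size of its mc-atoms, and
$\|P\|=\sum_{r\in P}\|r\|$. Logarithms are binary, and all constants hidden
in asymptotic notation are absolute.

For an mca-program $P$ and a set of atoms $M$, let $P_M$ consist of the
clauses
\[
a\lar A_1,\ldots,A_p,
\]
one for each clause $r\in P$ of the form (\ref{clause}) such that $M$
satisfies none of $A_{p+1},\ldots,A_q$, and each $a\in\hs(r)\cap M$. Since
mc-atoms are monotone, $P_M$ has a least model $\lm(P_M)$, and
$\lm(P_M)\subseteq M$. The bottom-up computation of $\lm(P_M)$ is what
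\cite{mnt04} calls the canonical computation of the reduct of $P$ for $M$.
The results of \cite[Sections 3--5]{mnt04} therefore give the following
description of stable models, which the reader may take as the definition.

\begin{proposition}\label{stable}
A set $M$ is a stable model of an mca-program $P$ if and only if
$M\models P$ and $M=\lm(P_M)$.
\end{proposition}

We identify normal programs with mca-programs in which every mc-atom has the
form $1\{a\}$. We identify disjunctive programs with those that may, in
addition, have heads $1\{c_1,\ldots,c_m\}$, standing for
$c_1\vee\ldots\vee c_m$. By \cite[Sections 6 and 8]{mnt04}, the stable
models of these mca-programs are the usual stable models in the first case
and the possible models in the second. We allow constraints in all
formalisms. This is only a convenience, as $\lar B$ can be replaced with
$f\lar B,\n(f)$ for a new atom $f$.

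Next, we define translations, in the spirit of \cite{j06}. Programs to be
translated are built over an infinite set $\At$. Atoms outside $\At$ are
{\em auxiliary}.

\begin{definition}\label{transl}
A {\em translation} $\tau$ assigns to each clause $r$ of one formalism a
program $\tau(r)$ of another so that:
\begin{enumerate}
\item each atom of $\tau(r)$ occurs in $r$ or is auxiliary, and programs
assigned to different clauses share no auxiliary atoms;
\item for every program $P$, the map $N\mapsto N\cap\At$ takes the set of
stable models of $\tau(P)=\bigcup_{r\in P}\tau(r)$ onto the set of stable
models of $P$.
\end{enumerate}
The translation is {\em faithful} if this map is one-to-one for every $P$.
It is {\em linear} if $\|\tau(r)\|/\|r\|$ is bounded.
\end{definition}

We do not require $\tau$ to be computable or to leave normal clauses
unchanged. The program $\tau(r)$ may use positive and negative recursion in
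any way.

\section{Horn definitions of mc-atoms}\label{horn}

By a {\em Horn program} we mean a normal program with no negation and no
constraints. When a set of atoms is added to a program, we regard its
elements as facts.

\begin{definition}
A {\em Horn definition} of $kX$ is a Horn program $H$, with a {\em goal}
atom $h\notin X$, such that for every $S\subseteq X$ we have
$h\in\lm(H\cup S)$ if and only if $|S|\geq k$. We denote by $\eta(n,k)$ the
least size of a Horn definition of $kX$, where $|X|=n$.
\end{definition}

If $k\geq1$, then every atom of $X$ occurs in $H$ and so $\eta(n,k)\geq n$.
The following upper bound is well known.

\begin{proposition}\label{aks}
$\eta(n,k)=O((n+1)\log(k+2))$.
\end{proposition}
\begin{proof}
For $k=0$, take the fact $h$. Let $k\geq1$. By \cite{aks83}, $m$ inputs can
be sorted by a network of $O(m\log m)$ comparators. Read the inputs in
groups of at most $k$. Sort each group together with the $k$ largest values
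so far, and keep the $k$ largest. At the end, the smallest value kept is the
value of $kX$. This takes $O(n\log(k+1))$ comparators. Each is a conjunction
and a disjunction, that is, three Horn clauses. \qed
\end{proof}

To use a Horn definition of $A=kX$ inside a larger program, we isolate it.
We take a definition of least size, rename each of its atoms $a$ to a new
auxiliary atom $a'$, and add the clauses $x'\lar x$ for $x\in X$. We denote
the result by $\Def(A,d)$, where $d$ is the renamed goal. Its size is
$O(|X|+\eta(|X|,k))$, and all its heads are auxiliary.

For the lower bound we need a normal form. The {\em graph} of a Horn program
has an edge from $a$ to $g$ if $a$ occurs in the body of a clause with the
head $g$. We then call $g$ a {\em successor} of $a$, and $a$ a {\em
predecessor} of $g$. A Horn definition of $kX$ is {\em sparse} if no atom of
$X$ is the head of a clause, and every atom has at most two predecessors and
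at most two successors.

\begin{proposition}\label{sparse}
If $1\leq k\leq n=|X|$, then $kX$ has a sparse Horn definition with
$O(\eta(n,k))$ atoms.
\end{proposition}
\begin{proof}
Start with $\Def(kX,h)$. Replace each clause $g\lar B$ with $g\lar u$ and
$u\lar B$, where $u$ is new. Now each head is defined as the conjunction or
as the disjunction of its predecessors. Break long conjunctions and
disjunctions into binary ones by means of new atoms. Finally, if an atom $a$
has $m>2$ successors, add the clauses
$a_1\lar a$, $a_2\lar a_1,\ldots,a_m\lar a_{m-1}$, with new atoms $a_i$, and
let the $i$-th successor use $a_i$ instead of $a$. Each of the three passes
preserves the derivability of old atoms and increases the size by at most a
constant factor. \qed
\end{proof}

\section{A lower bound for Horn definitions}\label{lower}

Throughout this section, $X=\{1,\ldots,n\}$, $4\leq k\leq n/2$, and $H$ is a
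sparse Horn definition of $kX$ with the goal $h$ and with $\nu\geq n$ atoms.
For $S\subseteq X$, we write $\cl(S)=\lm(H\cup S)$. We set
\[
c=\lceil\nu/n\rceil,\qquad \ell=8c,\qquad b=2^{\ell+1}.
\]
Our aim is to bound $k$ in terms of $c$.

For $x\in X$, let $\Gamma(x)$ be the set of atoms reachable from $x$ by a
directed path with at most $\ell$ edges. Since $H$ is sparse,
$|\Gamma(x)|<b$, and each atom belongs to $\Gamma(x)$ for fewer than $b$
elements $x$. Hence
\begin{equation}\label{meet}
|\{y\in X\colon\Gamma(x)\cap\Gamma(y)\neq\emptyset\}|<b^2
\qquad\text{for every }x\in X.
\end{equation}

We say that $x\in X$ is {\em confined} at $D\subseteq X$ if every successor
of every atom in $\cl(D\cup\{x\})\setminus\cl(D)$ belongs to $\Gamma(x)$.
Confined elements that lie far apart do not interact.

\begin{lemma}\label{many}
Let $D,Y\subseteq X$, with $Y\neq\emptyset$. If all elements of $Y$ are
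confined at $D$ and the sets $\Gamma(x)$, $x\in Y$, are pairwise disjoint,
then
\[
\cl(D\cup Y)=\bigcup_{x\in Y}\cl(D\cup\{x\}).
\]
\end{lemma}
\begin{proof}
Let $U$ be the right-hand side. Since
$D\cup Y\subseteq U\subseteq\cl(D\cup Y)$, it suffices to show that $U$ is a
model of $H$. Consider a clause with a head $g$ and with its body contained
in $U$. If the body is contained in $\cl(D)$, then
$g\in\cl(D)\subseteq U$. Otherwise, each body atom outside $\cl(D)$ belongs
to $\cl(D\cup\{x\})\setminus\cl(D)$ for some $x\in Y$, and then
$g\in\Gamma(x)$. By disjointness, $x$ is the same for all these atoms. Thus,
the whole body is contained in $\cl(D\cup\{x\})$, and $g$ belongs to that
set too. \qed
\end{proof}

Suppose that $|D|\leq k-2$ and $|D\cup Y|\geq k$. Then $h$ belongs to the
left-hand side of the equality and not to the right-hand side, so the
hypotheses of the lemma must fail. We will try to construct such sets $D$
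and $Y$ nevertheless. Each failed attempt will use up an atom of $\Gamma(x)$
for many elements $x$, and that can happen only a limited number of times.

For $B\subseteq X$ and integers $s\geq1$ and $0\leq i\leq n$, we define
\[
L(B,s,i)=\bigcup\{\cl(B\cup W)\colon W\subseteq\{1,\ldots,i\},\ |W|\leq s\}.
\]
This set is monotone in $B$, $s$ and $i$. Let us fix $B$ and $s$, and put
\[
\Delta_x=L(B,s,x)\setminus L(B,s,x-1)\qquad(x\in X).
\]
We call $x$ {\em light} if $|\Delta_x|\leq\ell$. The sets $\Delta_x$ are
pairwise disjoint and $\nu\leq cn$. Therefore,
\begin{equation}\label{light}
\text{at most $n/8$ elements of $X$ are not light.}
\end{equation}
We say that a set $B'$ with $B\subseteq B'\subseteq X$ {\em exposes} $x$ if
$\Gamma(x)$ contains an atom of
\[
L(B',bs,x)\setminus L(B,s,x).
\]
Both notions are relative to $B$ and $s$. The next lemma shows that a few
extra facts confine a light element, as long as it is not exposed.

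\begin{lemma}\label{one}
For every light $x\in X\setminus B$ there is a set
$C_x\subseteq\{1,\ldots,x-1\}$, with $|C_x|<bs$, that has the following
property. If $B\subseteq B'\subseteq X$, the set $B'$ does not expose $x$,
and
\[
B\cup C_x\subseteq D\subseteq B'\cup C_x,
\]
then $x$ is confined at $D$.
\end{lemma}
\begin{proof}
Since $x\notin B$ and $x$ is not the head of a clause, $x\in\Delta_x$. Let
$Z$ be the set of atoms reachable from $x$ by directed paths that stay in
$\Delta_x$. Let $F$ be the set of atoms outside $Z$ that are successors of
atoms in $Z$. Then $F\cap\Delta_x=\emptyset$. Since $|Z|\leq\ell$, we also
have $Z\cup F\subseteq\Gamma(x)$ and $|F|\leq2\ell$.

For each $g\in F\cap L(B,s,x-1)$, choose $W_g\subseteq\{1,\ldots,x-1\}$ such
that $|W_g|\leq s$ and $g\in\cl(B\cup W_g)$. Let $C_x$ be the union of these
sets. Then $|C_x|\leq2\ell s<bs$.

Let $B'$ and $D$ be as in the statement. We first show that
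\begin{equation}\label{front}
F\cap\cl(D\cup\{x\})\subseteq\cl(D).
\end{equation}
Let $g$ belong to the left-hand side. The set $W=C_x\cup\{x\}$ is contained
in $\{1,\ldots,x\}$ and has at most $bs$ elements, and
$D\cup\{x\}\subseteq B'\cup W$. Thus, $g\in L(B',bs,x)$. Since
$g\in\Gamma(x)$ and $B'$ does not expose $x$, we get $g\in L(B,s,x)$. Since
$g\notin\Delta_x$, we get $g\in L(B,s,x-1)$. Hence
$g\in\cl(B\cup W_g)\subseteq\cl(D)$, which proves (\ref{front}).

Next, we show that $\cl(D\cup\{x\})\subseteq\cl(D)\cup Z$. If not, let $g$
be an atom outside $\cl(D)\cup Z$ that appears earliest in the bottom-up
computation of $\cl(D\cup\{x\})$. As $g\notin D\cup\{x\}$, it is derived by
a clause of $H$ whose body is contained in $\cl(D)\cup Z$. That body is not
contained in $\cl(D)$, because $g\notin\cl(D)$. So it meets $Z$, and
$g\in F$. This contradicts (\ref{front}).

All successors of atoms in $Z$ belong to $Z\cup F\subseteq\Gamma(x)$. Thus,
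$x$ is confined at $D$. \qed
\end{proof}

It is essential that $C_x$ does not depend on $B'$. We now sample many
elements $x$ and form the union of their sets $C_x$. Each sample is then
independent of the part of the union contributed by the others.

\begin{lemma}\label{step}
Let $s\geq1$ and $e\geq2$ be integers, and let $B\subseteq X$ satisfy
$|B|\leq k-b^3se$. Then there is a set $B'$, with
$B\subseteq B'\subseteq X$ and $|B'|=k-e$, that exposes at least $n/8$
elements of $X$.
\end{lemma}
\begin{proof}
Assume that there is no such set. Take the sets $C_x$ from Lemma \ref{one},
and put $C_x=\emptyset$ if $x\in B$ or $x$ is not light.

For $U\subseteq X$ with $|U|\leq k-e$, let $\pad(U)=U\cup\{1,\ldots,i\}$,
where $i\geq0$ is least such that this set has exactly $k-e$ elements.
Enlarging $U$ cannot increase $i$. Consequently,
\begin{equation}\label{pad}
\pad(U\cup C)\subseteq\pad(U)\cup C
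\qquad\text{whenever }|U\cup C|\leq k-e.
\end{equation}

Let $m=8e$. Choose $x_1,\ldots,x_m\in X$ independently and uniformly at
random, and define
\[
D=\pad\Big(B\cup\bigcup_{i=1}^mC_{x_i}\Big),\qquad
D_j=\pad\Big(B\cup\bigcup_{i\neq j}C_{x_i}\Big)\quad(1\leq j\leq m).
\]
These sets are well defined, as
$|B|+mbs\leq k-b^3se+8bse\leq k-e$. By (\ref{pad}),
\begin{equation}\label{between}
B\cup C_{x_j}\subseteq D\subseteq D_j\cup C_{x_j}.
\end{equation}

Call an index $j$ {\em good} if none of the following events occurs:
\begin{enumerate}
\item $x_j$ is not light;
\item $x_j\in D_j$;
\item $D_j$ exposes $x_j$;
\item $\Gamma(x_j)$ meets $\Gamma(x_i)$ for some $i\neq j$.
\end{enumerate}
Fix all $x_i$ with $i\neq j$. This fixes $D_j$, while $x_j$ remains uniform
on $X$. The first event has probability at most $1/8$, by (\ref{light}). The
second has probability at most $k/n\leq1/2$. The third has probability less
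than $1/8$, by our assumption applied to $D_j$. By (\ref{meet}) and
$n\geq k\geq b^3e$, the fourth has probability at most
$mb^2/n\leq8/b\leq1/8$. Thus, $j$ is good with probability at least $1/8$,
and the expected number of good indices is at least $e$.

Fix an outcome with at least $e$ good indices, and let
$Y=\{x_j\colon j\text{ is good}\}$. The sets $\Gamma(x_j)$, for good $j$,
are pairwise disjoint. In particular, $|Y|\geq e$. If $j$ is good, then
$x_j\notin D_j$ and $x_j\notin C_{x_j}$. By (\ref{between}), $x_j\notin D$
and so $x_j\notin B$. By (\ref{between}) and Lemma \ref{one} with $B'=D_j$,
the element $x_j$ is confined at $D$.

We now have $|D\cup Y|\geq(k-e)+e=k$, and so $h\in\cl(D\cup Y)$. By Lemma
\ref{many}, $h\in\cl(D\cup\{x\})$ for some $x\in Y$. However,
$|D\cup\{x\}|=k-e+1<k$, a contradiction. \qed
\end{proof}

Iterating Lemma \ref{step} gives the lower bound.

\begin{theorem}\label{horn-lb}
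Let $4\leq k\leq n/2$ and $|X|=n$. Every sparse Horn definition of $kX$ has
more than $\frac1{64}\,n\log\log k$ atoms. Consequently,
$\eta(n,k)=\Omega(n\log\log k)$.
\end{theorem}
\begin{proof}
Let $T=8b$ and $Q=b^{T+2}$, and assume that $k\geq2Q^T$. For
$0\leq t\leq T$, put $s_t=b^t$ and $e_t=2Q^{T-t}$. We construct subsets
$B_0\subseteq\ldots\subseteq B_T$ of $X$ with $|B_t|=k-e_t$. The set $B_0$
is arbitrary. For $t<T$, we have $b^3s_te_{t+1}\leq Qe_{t+1}=e_t$. So Lemma
\ref{step} applies to $B=B_t$, $s=s_t$ and $e=e_{t+1}$. We let $B_{t+1}$ be
the set it provides.

For each $x\in X$, the sets
\[
\Gamma(x)\cap L(B_t,s_t,x),\qquad t=0,\ldots,T,
\]
form a nondecreasing chain. Since $|\Gamma(x)|<b$, the chain grows fewer
than $b$ times. On the other hand, $s_{t+1}=bs_t$. Thus, by the choice of
$B_{t+1}$, at least $n/8$ of the $n$ chains grow between $t$ and $t+1$. It
follows that $bn=Tn/8<bn$, which is impossible.

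Hence $k<2b^{T(T+2)}$. Since $T(T+2)\leq2T^2=2^{2\ell+9}$ and $\ell\geq8$,
\[
\log k<1+(\ell+1)2^{2\ell+9}\leq2^{3\ell+5}\leq2^{4\ell}.
\]
Therefore, $\log\log k<32c\leq64\nu/n$. The second assertion follows by
Proposition \ref{sparse}. \qed
\end{proof}

\section{Faithful translations of mca-programs}\label{faithful}

We will now extract Horn definitions from faithful translations. Throughout
this section, $\tau$ is a faithful translation into mca-programs. We apply
it only to clauses of the forms $h\lar kX$, $u\lar v$ and $u\lar$, and it
need not be defined on any others.

For a clause $r$, let $V_r$ be the set of atoms of $r$, and let $U_r$ be the
set of auxiliary atoms of $\tau(r)$. For
$V_r\subseteq K\subseteq V_r\cup U_r$ and $S\subseteq V_r$, we define
\[
f_{r,K}(S)=\lm(\tau(r)_K\cup S)\cap V_r.
\]
The map $f_{r,K}$ is monotone and idempotent, and $S\subseteq f_{r,K}(S)$.
We call $K$ a {\em state} of $r$ if $K\models\tau(r)$ and
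$K=\lm(\tau(r)_K\cup V_r)$. Informally, a state is a consistent way to set
the auxiliary atoms when all atoms of $r$ are true. The map $f_{r,K}$
records what $\tau(r)$ can derive in that state.

Let $P$ be a program and let $V=\bigcup_{r\in P}V_r$. A set $Y\subseteq V$
is {\em closed} under a family $(K_r)_{r\in P}$ if
$f_{r,K_r}(Y\cap V_r)\subseteq Y$ for every $r\in P$. The family is {\em
generating} if each $K_r$ is a state of $r$ and $V$ is the only closed set.

\begin{lemma}\label{count}
If $V$ is a stable model of $P$, then $P$ has exactly one generating family.
Otherwise, it has none.
\end{lemma}
\begin{proof}
Sets $N$ with $V\subseteq N\subseteq V\cup\bigcup_rU_r$ correspond
one-to-one to families $(K_r)_{r\in P}$ with
$V_r\subseteq K_r\subseteq V_r\cup U_r$, by $K_r=N\cap(V_r\cup U_r)$. We
have $N\models\tau(P)$ if and only if $K_r\models\tau(r)$ for all $r$.
Moreover, $\tau(P)_N=\bigcup_r\tau(r)_{K_r}$. Let $E=\lm(\tau(P)_N)$, let
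$Y$ be the least closed set, and let
\[
E_r=\lm(\tau(r)_{K_r}\cup(Y\cap V_r)).
\]
Since $Y$ is closed, $E_r\cap V_r=Y\cap V_r$. Since the sets $U_r$ are
disjoint, the restriction of $\bigcup_{r}E_r$ to any $V_r\cup U_r$ is $E_r$.
Thus, $\bigcup_rE_r$ is a model of $\tau(P)_N$ and contains $E$. Conversely,
$E\cap V$ is closed. So $Y\subseteq E$, and $E_r\subseteq E$ for all $r$.

It follows that $E=\bigcup_rE_r$ and $E\cap V=Y$. Hence $E=N$ if and only if
$Y=V$ and $K_r=\lm(\tau(r)_{K_r}\cup V_r)$ for all $r$. By Proposition
\ref{stable}, generating families correspond one-to-one to stable models $N$
of $\tau(P)$ with $N\cap\At=V$. The assertion follows, as $\tau$ is
faithful. \qed
\end{proof}

Lemma \ref{count} forces the translations of the simplest clauses to behave
like the clauses themselves.

\begin{lemma}\label{simple}
Let $u,v\in\At$ be different atoms.
\begin{enumerate}
\item The clause $r=(u\lar)$ has a state $K$ with $u\in f_{r,K}(\emptyset)$.
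\item The clause $r=(u\lar v)$ has a state $K$ with $u\in f_{r,K}(\{v\})$.
\item Every state $K$ of $r=(u\lar v)$ satisfies $f_{r,K}(\{u\})=\{u\}$ and
$f_{r,K}(\emptyset)=\emptyset$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The program $\{u\lar\}$ has a generating family, and $\emptyset$ is not
closed under it.

(2) The program $\{u\lar v,\ v\lar\}$ has a generating family, and $\{v\}$
is not closed under it. The clause $v\lar$ cannot be the reason, as it does
not contain $u$.

(3) If $v\in f_{r,K}(\{u\})$, then $K$ and the state from (1) form a
generating family for $\{u\lar v,\ u\lar\}$. However, $\{u,v\}$ is not a
stable model of that program. So $f_{r,K}(\{u\})=\{u\}$ and
$f_{r,K}(\emptyset)\subseteq\{u\}$. If $u\in f_{r,K}(\emptyset)$, then $K$
and the state of $v\lar u$ given by (2) form a generating family for
$\{u\lar v,\ v\lar u\}$. Again, $\{u,v\}$ is not a stable model. \qed
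\end{proof}

\begin{proposition}\label{extract}
Let $r$ be the clause $h\lar kX$, where $h\notin X$. Then $r$ has exactly
one state $K$. For every $S\subseteq X$, we have $h\in f_{r,K}(S)$ if and
only if $S\models kX$.
\end{proposition}
\begin{proof}
Let $V=X\cup\{h\}$. It is a stable model of
$\{r\}\cup\{u\lar\ \colon u\in V\}$. So this program has exactly one
generating family, and $r$ has a state. Every state of $r$, together with
the states from Lemma \ref{simple}(1), forms a generating family. Hence the
state $K$ of $r$ is unique.

For $S\subseteq X$, consider the program
\[
P(S)=\{r\}\cup\{u\lar\ \colon u\in S\}\cup\{u\lar h\colon u\in X\}.
\]
The set $V$ is a stable model of $P(S)$ if and only if $S\models kX$.

If $h\in f_{r,K}(S)$, then $K$ and the states from Lemma \ref{simple}(1) and
(2) form a generating family for $P(S)$. By Lemma \ref{count},
$S\models kX$.

If $h\notin f_{r,K}(S)$, let $Y=f_{r,K}(S)$, so that
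$S\subseteq Y\subseteq X$. We claim that $Y$ is closed under every family of
states for $P(S)$. For $r$, this holds because $K$ is its only state and
$f_{r,K}$ is idempotent. For the facts, it holds because $S\subseteq Y$. For
the clauses $u\lar h$, it holds by Lemma \ref{simple}(3). Since $Y\neq V$,
no family is generating. By Lemma \ref{count}, $S\not\models kX$. \qed
\end{proof}

We say that an mca-program has {\em rank} at most $j$ if every mc-atom that
occurs non-negated in a body has bound at most $j$. Heads and negated
mc-atoms are not restricted. Normal and disjunctive programs have rank at
most 1. We can now state our main lower bound.

\begin{theorem}\label{main}
Let $\tau$ be a faithful translation into mca-programs, and let $r$ be the
clause $h\lar kX$, where $h\notin X$ and $|X|=n$. If $\tau(r)$ has rank at
most $j$, where $j\geq1$, then $\eta(n,k)=O(\|\tau(r)\|\log(j+1))$.
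Consequently, for $4\leq k\leq n/2$,
\[
\|\tau(r)\|=\Omega\left(\frac{n\log\log k}{\log(j+1)}\right).
\]
In particular, $\|\tau(r)\|=\Omega(n\log\log k)$ if $\tau(r)$ is a normal or
a disjunctive program.
\end{theorem}
\begin{proof}
Let $K$ be the state of $r$. We build a Horn program $H$. For each clause
$r'\in\tau(r)$ of the form (\ref{clause}) such that $K$ satisfies none of
$A_{p+1},\ldots,A_q$, we take new atoms $d,d_1,\ldots,d_p$ and include in
$H$
\[
\Def(A_i,d_i)\ \ (1\leq i\leq p),\qquad d\lar d_1,\ldots,d_p,\qquad
a\lar d\ \ (a\in\hs(r')\cap K).
\]
For every $S\subseteq X$, the sets $\lm(H\cup S)$ and $\lm(\tau(r)_K\cup S)$
agree on $V_r\cup U_r$. By Proposition \ref{extract}, $H$ is a Horn
definition of $kX$ with the goal $h$. By Proposition \ref{aks},
$\|H\|=O(\|\tau(r)\|\log(j+1))$. The remaining assertions follow from
Theorem \ref{horn-lb}. \qed
\end{proof}

Thus, large bounds cannot even be traded for constant ones. A linear
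faithful translation of $h\lar kX$, with $k\leq n/2$, must still contain a
bound of size $(\log k)^{\varepsilon}$ for all large $k$, where
$\varepsilon>0$ depends on the translation.

\section{Mca-programs and normal logic programming}\label{normal}

We complement Theorem \ref{main} with two translations into normal programs.
The first shows that Horn definitions account for the whole cost of a
faithful translation. The second shows that this cost disappears when
faithfulness is dropped.

Both rely on the classical fact that the number of ones among $n$ bits can
be computed in binary, and compared with a constant, by a Boolean circuit
with $O(n+1)$ gates \cite[Chapter 3]{w87}. (Count each half recursively and
add the results with $O(\log n)$ gates.) We may assume that all gates are
constants or binary NOR gates. We represent a NOR gate $g$ with inputs $u$
and $v$ by the clause $g\lar\n(u),\n(v)$, the constant 1 by a fact, and the
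constant 0 by an atom with no clauses.

Let $r$ be a clause of the form (\ref{clause}). In the description below,
$M$ stands for the set of true atoms of $\At$, and all atoms not occurring
in $r$ are auxiliary. The program $\tau_1(r)$ consists of:
\begin{enumerate}
\item[(a)] the clause $\bar a\lar\n(a)$, for each atom $a$ of $r$;
\item[(b)] a circuit of size $O(\|r\|)$, with the inputs $\bar a$, whose
output $\app$ is true exactly when $M\models\bd(r)$ and whose output $\err$
is true exactly when $M\not\models r$, together with the constraint
$\lar\err$;
\item[(c)] the programs $\Def(A_i,d_i)$, for $1\leq i\leq p$;
\item[(d)] the clause $d\lar\app,d_1,\ldots,d_p$ and, for each $a\in\hs(r)$,
the clause $a\lar d,\n(\bar a)$.
\end{enumerate}
The program $\tau_2(r)$ guesses which atoms will establish each $A_i$. It
consists of (a), (d) and:
\begin{enumerate}
\item[(b$'$)] the clauses $\inn_{i,a}\lar\n(\out_{i,a})$ and
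$\out_{i,a}\lar\n(\inn_{i,a})$, for $1\leq i\leq p$ and $a\in X_i$, together
with a circuit and a constraint as in (b), changed as follows. The circuit
also reads the sets $S_i=\{a\in X_i\colon\inn_{i,a}\text{ is true}\}$. Its
output $\err$ is true also when $M\models\bd(r)$ and $|S_i|\neq k_i$ for
some $i\leq p$;
\item[(c$'$)] for $1\leq i\leq p$, the clauses $d_{i,a}\lar a$ and
$d_{i,a}\lar\n(\inn_{i,a})$, where $a\in X_i$, and the clause with the head
$d_i$ and the body $\{d_{i,a}\colon a\in X_i\}$.
\end{enumerate}

\begin{theorem}\label{upper}
Both $\tau_1$ and $\tau_2$ are translations of mca-programs into normal
programs. The translation $\tau_2$ is linear. The translation $\tau_1$ is
faithful, and
\[
\|\tau_1(r)\|=O\Big(\|r\|+\sum_{i=1}^p\eta(|X_i|,k_i)\Big).
\]
\end{theorem}
\begin{proof}
The size bounds follow from the construction. Let $P$ be an mca-program. We
call the auxiliary atoms of (a), (b) and (b$'$) {\em control atoms}. Clauses
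with control atoms as heads have no positive body atoms, and in a stable
model such an atom is true exactly when it has a clause with a true body.
So in a stable model $N$ they have the values described above. These values
are determined by $M=N\cap\At$ and, for $\tau_2$, by the sets $S_i$ chosen
for the clauses of $P$.

Fix $M$ and, for $\tau_2$, the sets $S_i$. Only control atoms and atoms of
$\At$ occur negated. Hence these data determine the Gelfond-Lifschitz reduct
$R$ of the non-constraint clauses. The control atoms in $\lm(R)$ are exactly
those the data make true. Therefore, the only candidate for a stable model
with these data is $\lm(R)$. It is one if and only if all atoms $\err$ are
false and the set $Y=\lm(R)\cap\At$ equals $M$.

For $\tau_1$, all atoms $\err$ are false exactly when $M\models P$. By (c)
and (d), $Y$ is the least set that includes $\hs(r)\cap M$ whenever
$r\in P$, $M\models\bd(r)$ and $Y\models A_1,\ldots,A_p$. Since
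$Y\subseteq M$ and mc-atoms are monotone, $Y=\lm(P_M)$. By Proposition
\ref{stable}, $\tau_1$ is a faithful translation.

For $\tau_2$, the set $Y$ is the least set that includes $\hs(r)\cap M$
whenever $r\in P$, $M\models\bd(r)$ and the sets $S_1,\ldots,S_p$ chosen for
$r$ are contained in $Y$. Suppose that all atoms $\err$ are false. Then
$M\models P$. Moreover, if $M\models\bd(r)$, then every set containing $S_i$
satisfies $A_i$. Thus, $Y\subseteq\lm(P_M)\subseteq M$. If $Y=M$, it follows
that $M$ is a stable model of $P$.

Conversely, let $M$ be a stable model of $P$, and let
$\emptyset=Y_0\subseteq Y_1\subseteq\ldots$ be the stages of the bottom-up
computation of $\lm(P_M)=M$. For each $r\in P$ with $M\models\bd(r)$, take
the least $t$ such that $Y_t\models A_1,\ldots,A_p$, and choose
$S_i\subseteq X_i\cap Y_t$ with $|S_i|=k_i$. For the other clauses, let
$S_i=\emptyset$. Then all atoms $\err$ are false. If a clause contributes to
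$Y_{t+1}$, then its body is true in $M$ and its sets $S_i$ are contained in
$Y_t$. By induction, $Y_t\subseteq Y$ for all $t$, and so $Y=M$. \qed
\end{proof}

The proof does not change if a clause is listed in $P$ several times, each
time with its own auxiliary atoms. Theorems \ref{main} and \ref{upper}
determine the cost of a faithful normalization in terms of $\eta$.

\begin{corollary}
Let $1\leq k\leq n=|X|$ and $h\notin X$. The least size of $\tau(h\lar kX)$,
over all faithful translations $\tau$ of mca-programs into normal programs,
is $\Theta(\eta(n,k))$. The same holds for translations into disjunctive
programs.
\end{corollary}

\section{Mca-programs, NSS-programs and disjunctive logic programs}
\label{compare}

We take NSS-programs in the form used in \cite[Section 7]{mnt04}. Their
clauses are built, without negation, of expressions $kXl$. Such an
expression has size $|X|+1$ and holds in $M$ if $k\leq|M\cap X|\leq l$. That
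section gives linear faithful translations $e_{\mathit{mca}}$, from
NSS-programs to mca-programs, and $e_{\mathit{ca}}$, in the opposite
direction. They use no auxiliary atoms, except that before applying
$e_{\mathit{ca}}$ we remove constraints as in Section \ref{prelim}. With
$kX$ read as $kX|X|$, the translation $e_{\mathit{ca}}$ leaves the clauses
$h\lar kX$, $u\lar v$ and $u\lar$ unchanged.

For formalisms $\mathcal F$ and $\mathcal G$, we write
$\mathcal F\preceq\mathcal G$ if there is a linear faithful translation from
$\mathcal F$ to $\mathcal G$. We write $\mathcal F\equiv\mathcal G$ if also
$\mathcal G\preceq\mathcal F$, and $\mathcal F\prec\mathcal G$ if not. The
following theorem strengthens the main result of \cite{mnt04} to a complete
classification.

\begin{theorem}\label{class}
With disjunctive programs interpreted by possible models,
\[
\text{normal}\ \equiv\ \text{disjunctive}\ \prec\
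\text{NSS}\ \equiv\ \text{mca}.
\]
If faithfulness is not required, then each of the four formalisms has a
linear translation into each of the others.
\end{theorem}
\begin{proof}
Normal programs are disjunctive programs, and those are mca-programs. The
translations $e_{\mathit{ca}}$ and $e_{\mathit{mca}}$ give the remaining
relations $\preceq$ from left to right, as well as the second equivalence.
This much is due to \cite{mnt04}.

On disjunctive programs, $\tau_1$ is linear by Theorem \ref{upper}. This
gives the first equivalence. (A reduction of possible models to stable
models already appears in \cite{si94}.)

Let $|X|=2k$. The clause $h\lar kX$ has size $O(k)$. By Theorem \ref{main},
a faithful translation into normal or disjunctive programs maps it to a
program of size $\Omega(k\log\log k)$. So no such translation of
mca-programs is linear. Section \ref{faithful} uses only programs that are
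also NSS-programs with the same stable models. Thus, the same conclusion
holds for NSS-programs.

For the last assertion, use $\tau_2$ for mca-programs. For an NSS-clause
$r$, apply $\tau_2$ to the clauses of $e_{\mathit{mca}}(r)$, with auxiliary
atoms private to $r$. \qed
\end{proof}

The method of Section \ref{faithful} also separates mca-programs from the
programs of \cite{mnt08}. There, any monotone condition $A$ on subsets of a
finite set $X$ may take the place of $kX$.

\begin{corollary}
There are monotone conditions $A_n$ on $n$ atoms, decidable in polynomial
time, such that every faithful translation $\tau$ of programs with monotone
abstract constraints into mca-programs satisfies
$\|\tau(h\lar A_n)\|\geq2^{n^{\Omega(1)}}$.
\end{corollary}
\begin{proof}
A program made of clauses $h\lar A$, $u\lar v$ and $u\lar$ has its least
model as its only stable model \cite{mnt08}. So Proposition \ref{extract}
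holds for $A$ in place of $kX$, with the same proof. Let
$m=\|\tau(h\lar A)\|$. The rank of this program is at most $m$. The proof of
Theorem \ref{main} then gives a Horn program of size $O(m\log(m+1))$ that
derives $h$ from $S\subseteq X$ exactly when $S\models A$. Unfolding its
bottom-up computation gives a monotone circuit for $A$ of size polynomial in
$m$. Tardos \cite{t88} exhibited monotone functions that are computable in
polynomial time and need monotone circuits of size $2^{n^{\Omega(1)}}$. We
take them as $A_n$. \qed
\end{proof}

\section{Mc-atoms, monotone circuits and unit propagation}\label{circuits}

Theorem \ref{horn-lb} has two consequences outside logic programming. A {\em
monotone circuit} is a circuit of binary conjunctions and disjunctions, with
unrestricted fan-out and depth.

\begin{corollary}
Let $\kappa=\min(k,n-k+1)\geq5$. Every monotone circuit that decides whether
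at least $k$ of its $n$ inputs are true has $\Omega(n\log\log\kappa)$ gates.
In particular, monotone circuits for majority have $\Omega(n\log\log n)$
gates.
\end{corollary}
\begin{proof}
Exchanging conjunctions and disjunctions turns the threshold $k$ into
$n-k+1$. So we may assume that $k=\kappa\leq(n+1)/2$. If $k=(n+1)/2$, we fix
one input to be true, which leaves the threshold $(n-1)/2$ on $n-1$ inputs.
A circuit with $m$ gates gives a Horn definition of size $O(m)$, and Theorem
\ref{horn-lb} applies. \qed
\end{proof}

The condition ``fewer than $k$ atoms of $X$ are true'' has CNF encodings of
linear size. The smallest {\em propagation-complete} encodings known for
large $k$ have size $O(n\log k)$; see Krapivin, Przybocki and Subercaseaux
\cite{kps26}. Every propagation-complete encoding satisfies the hypothesis
of the next corollary. Thus, a superlinear number of literal occurrences is
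unavoidable.

\begin{corollary}
Let $4\leq k\leq n/2$ and $|X|=n$. Let $\varphi$ be a CNF formula, possibly
with auxiliary variables, such that for every $S\subseteq X$ unit
propagation refutes $\varphi\wedge\bigwedge S$ if and only if $|S|\geq k$.
Then $\varphi$ has $\Omega(n\log\log k)$ occurrences of literals.
\end{corollary}
\begin{proof}
We simulate unit propagation by a monotone computation, as in \cite{bknw09}.
Regard each literal $l$ as an atom, and write $\tilde l$ for its complement.
For each clause $l_1\vee\ldots\vee l_w$ of $\varphi$ and each $i$, take the
Horn clause with the head $l_i$ and the body
$\{\tilde l_j\colon j\neq i\}$. Add $h\lar v,\tilde v$ for each variable $v$
of $\varphi$. This program derives $h$ from $S$ exactly when unit
propagation refutes $\varphi\wedge\bigwedge S$. With new atoms for the
conjunctions of the prefixes and of the suffixes of
$\tilde l_1,\ldots,\tilde l_w$, the $w$ Horn clauses can be written in total
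size $O(w)$. Now apply Theorem \ref{horn-lb}. \qed
\end{proof}

\section{Discussion}\label{disc}

Our results show that mca-programs are strictly more succinct than normal
and disjunctive programs, when stable models are to be preserved one-to-one
and clause by clause. They also locate the source of the difference. By
Theorem \ref{upper}, mc-atoms in heads and under negation can be removed
faithfully at linear cost. A non-negated mc-atom in a body can be removed at
linear cost by guessing its support, but the guess multiplies stable models.
Proposition \ref{extract} shows that a faithful translation has no such
guess at its disposal and must count monotonically.

Several questions remain open. First, we have not determined the exact order
of $\eta(n,k)$. For $4\leq k\leq n/2$, it lies between
$\Omega(n\log\log k)$ and $O(n\log k)$. Our proof pays one exponential for
the size of $\Gamma(x)$ and another for the growth of the parameters along
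the iteration. Reaching $n\log k$ would require avoiding one of them.

Next, Theorem \ref{horn-lb} assumes that $k\leq n/2$. For circuits, duality
covers the other bounds. Horn programs may be cyclic, and duality then
replaces least fixpoints with greatest ones, to which the proof of Lemma
\ref{many} does not apply. We do not know whether $\eta(n,n-j)=O(n)$ for
every fixed $j$ and all large $n$, with a constant independent of $j$.

Finally, Theorem \ref{main} concerns translations that work clause by
clause, as those of \cite{mnt04} do. It leaves open whether a transformation
that inspects the whole program can be both linear and faithful.

\end{document}
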